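\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ques}[thm]{Question}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Null}{Null}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
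\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ab}{\mathrm{ab}}

\title[Maximal dynamical rank in positive characteristic]{Varieties of maximal dynamical rank in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Dinh and Sibony asked which $n$-dimensional manifolds carry a free abelian group of rank $n-1$ of automorphisms of positive entropy. We settle this problem for projective varieties of dimension $n\geq 3$ in positive characteristic. Every normal projective variety with such a group has an equivariant birational morphism onto the quotient of an abelian variety by a finite group acting freely outside a finite set. No assumption is made on the characteristic $p>0$, the singularities, the canonical class or ordinarity.

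The main ingredient is a structure theorem for the identity component of the fundamental group scheme of a variety with essentially finite cotangent bundle. Combined with the theory of companions, it takes the place of Yau's theorem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let $X$ be a normal projective variety of dimension $n$ over an algebraically closed field, and let $N^1(X)$ be the real vector space of numerical classes of Cartier divisors. An automorphism $g$ has \emph{positive entropy} if the spectral radius $\lambda(g)$ of $g^*$ on $N^1(X)$ is larger than $1$.

Dinh and Sibony \cite{DS} proved that a commutative group of automorphisms of a compact K\"ahler $n$-fold, whose nontrivial elements have positive entropy, is free abelian of rank at most $n-1$. F.~Hu \cite{Hu} obtained the same bound for projective varieties in every characteristic.

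\begin{defn}
A subgroup $G\subset\Aut(X)$ has \emph{maximal rank} if $G\cong\ZZ^{n-1}$ and every nontrivial element of $G$ has positive entropy.
\end{defn}

Such groups exist on the $n$-th power of any elliptic curve, and hence on some of its finite quotients and their blow-ups. The following question goes back to Dinh and Sibony (Remarque 4.10 in the arXiv version of \cite{DS}). Its study in positive characteristic began in \cite{Hu}.

\begin{ques}\label{ques}
Which varieties of dimension $n\geq3$ carry a group of maximal rank? Do they all come from abelian varieties?
\end{ques}

\subsection{Previous results}
\subsubsection{Characteristic zero}
Over $\mathbb{C}$, D.-Q.~Zhang \cite[Theorem 1.1]{Zh} proved that, after passing to a subgroup of finite index, $X$ is equivariantly birational to a finite quotient of an abelian variety in each of the following cases:
\begin{itemize}
\item $X$ is not rationally connected;
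\item $X$ is smooth and $K_X+\delta D$ is pseudo-effective, for a periodic reduced simple normal crossing divisor $D$ and some $0\leq\delta<1$;
\item $X$ is smooth and every periodic proper subvariety is a point.
\end{itemize}
Here a subvariety is \emph{periodic} if a subgroup of finite index preserves it. The proof uses the minimal model program and a singular version of Yau's characterization of torus quotients.

\subsubsection{Positive characteristic}
To our knowledge, the strongest result in characteristic $p$ is \cite[Theorem 1.3]{Hu}. It says that the Kodaira dimension is at most zero, and that the Albanese variety and its birational version have dimension $0$ or $n$. It gives no description of $X$ when these dimensions vanish, as they do for Kummer varieties.

Zhang's tools are not available here. The substitutes for Yau's theorem due to Mehta--Srinivas \cite{MS} and Ejiri--Yoshikawa \cite{EY} (see also \cite{La26}) concern smooth projective varieties which are ordinary or globally $F$-split. The examples for Question \ref{ques} include supersingular abelian varieties and varieties with wild quotient singularities.

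\subsection{The main results}
From now on, $k$ is an algebraically closed field of characteristic $p>0$, and $n\geq3$.

\begin{thmx}\label{main}
Let $X$ be a normal projective variety of dimension $n\geq3$ over $k$, and let $G\subset\Aut(X)$ have maximal rank. Then there are an abelian variety $B$, a finite group $\Delta$ of automorphisms of the variety $B$, and a birational morphism
$$f:X\longrightarrow B/\Delta$$
with the following properties:
\begin{enumerate}
\item $\Delta$ acts freely outside a finite subset of $B$;
\item the action of $G$ descends to $B/\Delta$, and lifts to an action on $B$ of an extension of $G$ by $\Delta$;
\item the exceptional locus of $f$ is the union of the periodic proper subvarieties of positive dimension, and its image is finite.
\end{enumerate}
\end{thmx}

\begin{corx}\label{cor}
In the situation of Theorem \ref{main}, the points with finite $G$-orbit are Zariski dense. Suppose moreover that $X$ is smooth, and that it contains no rational curve or no periodic proper subvariety of positive dimension. Then $X$ is an abelian variety.
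\end{corx}

We first contract the periodic subvarieties and obtain a variety $Y$ with isolated singularities. Over $\Fbar$, a Hodge index argument shows that the cotangent bundle of its smooth locus $U$ is essentially finite. The main problem is then to find an \'etale cover of $U$ with nonzero Albanese variety. This rests on the following result, whose terms are explained in Section \ref{prel}.

\begin{thmx}\label{key}
Let $U$ be a smooth variety of dimension $n\geq 3$ over $\Fbar$ with finite boundary, such that $\Omega^1_U$ is essentially finite. Suppose that $h\in\Aut(U)$ and that $x\in U$ is an isolated fixed point of $h^m$ for every $m\geq1$. Then the identity component $P$ of the fundamental group scheme $\pi(U,x)$ is nilpotent, and no power of $p$ kills its abelianization $P^{\ab}$.
\end{thmx}

Theorem \ref{key} produces a $p$-divisible group with an action of the \'etale fundamental group. Using companions and the action of $G$, we show that this action is unipotent on an open subgroup. A part of the dual $p$-divisible group then embeds in a Picard scheme, which must have positive dimension.

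\subsection*{Organization}
Section \ref{prel} collects the results that we use. Section \ref{contr} constructs the contraction, and Section \ref{cot} treats the cotangent bundle. Theorem \ref{key} is proved in Section \ref{nori}. Section \ref{irreg} constructs the irregular cover, and Section \ref{class} proves Theorem \ref{main} and Corollary \ref{cor}. Section \ref{exs} contains examples.

\section{Preliminaries}\label{prel}

We write $F$ for the absolute Frobenius morphism.

\subsection{The Hodge index theorem}
For nef classes $H_1,\dots,H_{n-2}$ on a projective $n$-fold, the form $x\cdot y\cdot H_1\cdots H_{n-2}$ is not positive definite on any plane. We use this through the following standard lemma; see for instance \cite[Section 3.1]{HX}.

\begin{lem}\label{lor}
Let $q$ be a real symmetric bilinear form which is positive on some vector, and is not positive definite on any plane.
\begin{enumerate}
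\item If $q(b,b)>0$ and $q(x,b)=0$, then $q(x,x)\leq0$, with equality only if $x\in\ker q$.
\item If $q(x,x)\geq0$, $q(y,y)\geq0$ and $q(x,y)=0$, then $q(x,-)$ and $q(y,-)$ are linearly dependent.
\end{enumerate}
\end{lem}

If $A$ is nef and big and $H$ is ample, then $cA-H$ is pseudo-effective for some $c>0$. Thus replacing $H$ by $cA$ in a product of $n$ nef classes does not decrease the product.

\subsection{Varieties with finite boundary}
\begin{defn}
A smooth variety $U$ of dimension $n\geq3$ has \emph{finite boundary} if it is open in a normal projective variety $Y$ with $Y\setminus U$ finite. A \emph{surface section} $S\subset U$ is a complete intersection of $n-2$ members of a very ample system $|H|$ on $Y$, such that the successive intersections are smooth and lie in $U$.
\end{defn}

We have $\cO(U)=k$, and connected finite \'etale covers of $U$ again have finite boundary. Surface sections exist by Bertini's theorem. We use two results of Grothendieck.
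\begin{itemize}
\item The space $H^1(U,\cO)$ has finite dimension \cite[VIII, 2.3]{SGA2}.
\item For a surface section $S$, the inclusion induces an isomorphism
\begin{equation}\label{lef}
\pi_1(S)\cong\pi_1(U).
\end{equation}
Indeed, the fundamental group of the first hypersurface is the limit of those of its open neighborhoods \cite[XII, 3.5]{SGA2}. These have finite complement, so the limit is $\pi_1(U)$ by purity of the branch locus. The remaining steps are the Lefschetz theorem for smooth projective varieties.
\end{itemize}

\subsection{The fundamental group scheme}
Let $U$ have finite boundary. We call a vector bundle $E$ on $U$ \emph{essentially finite} if $F^{a*}E$ is trivial on some connected finite \'etale cover, for some $a\geq0$. Let $\cC(U)$ be the category of these bundles. They have degree zero on projective curves.

A morphism in $\cC(U)$ becomes a constant matrix after a finite flat pullback of this kind. So it has constant rank, and its kernel and cokernel lie in $\cC(U)$. Thus $\cC(U)$ is a Tannakian category, with the fiber at $x\in U(k)$ as fiber functor. Its group is Nori's profinite group scheme $\pi=\pi(U,x)$; see \cite{No,BV}. As $k$ is perfect,
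$$\pi=P\rtimes\Gamma,\qquad P=\pi^0,\qquad \Gamma=\pi(k)=\pi_1(U,x).$$
Pullback by $F$ corresponds to the Frobenius twist of representations.

Subgroups of group schemes are always closed subgroup schemes. A subgroup of a profinite group scheme is \emph{open} if it contains the kernel of a finite quotient. Its \emph{index} is the length of the coset scheme.

\begin{lem}\label{ext}
The category $\cC(U)$ is closed under extensions.
\end{lem}
\begin{proof}
After a pullback, it suffices to kill finitely many classes in $H^1(U,\cO)$. This space has finite dimension. So it is the sum of a subspace on which $F$ is nilpotent and a subspace spanned by $F$-fixed classes. The latter classes die on Artin--Schreier covers.
\end{proof}

\begin{lem}\label{ind}
Let $u:(U',x')\to(U,x)$ be a finite surjective morphism of smooth varieties with finite boundary, and assume $u_*\cC(U')\subset\cC(U)$. Then $\pi(U',x')\to\pi(U,x)$ is a closed immersion, and its coset scheme is naturally $u^{-1}(x)$.
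\end{lem}
\begin{proof}
The map $u^*u_*E\to E$ is surjective, which gives the first claim by \cite[Proposition 2.21]{DM}. The right adjoint $u_*$ of $u^*$ corresponds to induction. So the algebra $u_*\cO$ corresponds to the algebra of functions on the coset scheme.
\end{proof}

In particular, the \'etale cover attached to an open subgroup $\Gamma'\subset\Gamma$ has fundamental group scheme $P\rtimes\Gamma'$.

\subsection{Companions}
Let $T_0$ be a smooth geometrically connected variety over $\FF_q$. An $\ell$-adic \emph{coefficient} is a lisse Weil $\Qbar_\ell$-sheaf if $\ell\neq p$, and an overconvergent $F$-isocrystal with $\Qbar_p$-coefficients if $\ell=p$. Two coefficients are \emph{companions} if their Frobenius characteristic polynomials agree at all closed points, for given embeddings of $\Qbar$ in the coefficient fields.

\begin{thm}\label{comp}
The following statements hold.
\begin{enumerate}
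\item Let $\mathcal E$ be an irreducible coefficient with determinant of finite order. Its Frobenius eigenvalues are algebraic numbers of absolute value $1$ at all places not above $p$, including the infinite ones. For every prime $\ell$, including $p$, and every embedding $\Qbar\to\Qbar_\ell$, it has a companion. All its companions are irreducible.
\item If $T_0$ is projective and $\ell\neq p$, there are finitely many irreducible $\ell$-adic coefficients of given rank whose determinant has a given finite order.
\item The locus where the Newton polygon of a convergent $F$-isocrystal differs from the generic one is closed, and is empty or of pure codimension one. If it is empty, the $F$-isocrystal has a slope filtration.
\end{enumerate}
\end{thm}

Part (1) is Deligne's companion conjecture. It combines work of L.~Lafforgue, Deligne, Drinfeld, Abe, Abe--Esnault and Kedlaya; we quote it from \cite[Theorem 0.1.1]{KeII}. Part (2) is Deligne's finiteness theorem \cite[Theorem 1.1]{EK}. Part (3) is due to Grothendieck, Katz and de Jong--Oort; see \cite[Sections 3 and 4]{KeN}.

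\section{Contracting the periodic subvarieties}\label{contr}

\subsection{Nef eigenclasses}
\begin{defn}
Let a group $G$ act on a normal projective $n$-fold $X$. An \emph{eigenframe} is a collection of nef classes $L_1,\dots,L_n\in N^1(X)$ such that:
\begin{itemize}
\item $g^*L_i=\chi_i(g)L_i$ for characters $\chi_i:G\to\RR_{>0}$;
\item $(\log\chi_1,\dots,\log\chi_n)$ maps $G$ onto a lattice in $\{t\in\RR^n:\sum t_i=0\}$;
\item $A=L_1+\dots+L_n$ is big.
\end{itemize}
The eigenframe is \emph{ample} if $A$ is ample.
\end{defn}

These conditions persist for subgroups of finite index. The next proof is that of \cite{DS}; we include it to cover singular varieties in characteristic $p$.

\begin{prop}\label{frame}
A group of maximal rank has an eigenframe.
\end{prop}
\begin{proof}
Let $\chi_1,\dots,\chi_m$ be the distinct characters of nonzero nef common eigenvectors, and choose such eigenvectors $L_1,\dots,L_m$. For $g\in G$, the nef classes with $g^*L=\lambda(g)L$ form a nonzero $G$-invariant cone, which contains a common eigenvector. Both facts follow from the Perron--Frobenius theorem for cones. Hence $\lambda(g)=\max_i\chi_i(g)$.

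Spectral radii larger than $1$ of integer matrices of fixed size stay away from $1$. So $(\log\chi_i)_i$ embeds $G$ discretely in $\RR^m$. No vector in the image has all coordinates negative. Thus the image is not a lattice in $\RR^m$, and $m\geq n$.

We claim that $L_I=\prod_{i\in I}L_i$ is positive against ample classes whenever $|I|\leq n$. A minimal counterexample has the form $L_I\cdot L_a\cdot L_b$. Put $s=n-2-|I|$. For ample $H_0,\dots,H_s$, Lemma \ref{lor}(2) shows that
$$\frac{L_I\cdot L_a\cdot H_0\cdots H_s}{L_I\cdot L_b\cdot H_0\cdots H_s}$$
does not depend on $H_0$. By symmetry it is a positive constant. Applying $g^*$ gives $\chi_a(g)=\chi_b(g)$ for all $g$, a contradiction.

By the claim, the product of any $n$ of the $\chi_i$ is trivial. Since the characters are distinct, $m=n$. Finally $A^n\geq L_1\cdots L_n>0$.
\end{proof}

\begin{lem}\label{per}
Suppose that the action of $G$ on $X$ has an eigenframe, and let $0<d<n$.
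\begin{enumerate}
\item If $Z$ is a $d$-cycle whose intersection numbers with Cartier divisors are invariant under a subgroup of finite index, then $A^d\cdot Z=0$.
\item If $Z$ is a periodic subvariety of dimension $d$, then $L_i|_Z\equiv0$ for all $i$.
\end{enumerate}
In particular, if the eigenframe is ample, every periodic proper closed subset is finite.
\end{lem}
\begin{proof}
If $L_1^{a_1}\cdots L_n^{a_n}\cdot Z\neq0$, then $\prod\chi_i^{a_i}=1$. This forces $a_1=\dots=a_n$, which is impossible when $0<\sum a_i<n$. This proves (1).

For (2), let $H$ be ample and let $g$ preserve $Z$. As $Z$ is a component of a complete intersection, we have
\begin{align*}
\chi_i(g)\,L_i\cdot H^{d-1}\cdot Z
&=L_i\cdot((g^{-1})^*H)^{d-1}\cdot Z\\
&\leq c\,L_i\cdot((g^{-1})^*A)^{d-1}\cdot H^{n-d}
\leq c'\max_j\chi_j(g)^{-(d-1)},
\end{align*}
with $c,c'$ independent of $g$. Choose $g$ with $\log\chi_i(g)=(n-1)t+O(1)$ and $\log\chi_j(g)=-t+O(1)$ for $j\neq i$. Letting $t\to\infty$ gives $L_i\cdot H^{d-1}\cdot Z=0$. Since $L_i$ is nef, $L_i|_Z\equiv0$.
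\end{proof}

\subsection{The contraction}
Let $Z=\Null(A)$ be the union of the subvarieties $V$ with $A^{\dim V}\cdot V=0$. It equals the augmented base locus $\mathbb B_+(A)$ by \cite{Bi}, so it is a proper closed subset. We give it the reduced structure.

The condition $A^{\dim V}\cdot V=0$ says that all monomials in the $L_i$ vanish on $V$. Hence $Z$ is $G$-invariant. By Lemma \ref{per}, it is the union of the periodic proper subvarieties of positive dimension, as in \cite{Zh}.

\begin{lem}\label{tors}
Each $L_i$ lies in the span $N_0\subset N^1(X)$ of the line bundles whose restriction to $Z$ is torsion.
\end{lem}
\begin{proof}
Let $Z^\nu$ be the normalization of $Z$. Choose $g$ such that
$$\lambda:=\chi_i(g)=\max_j\chi_j(g)>1,$$
and such that $g$ preserves every connected component of $Z^\nu$ and of $Z^\nu\times_ZZ^\nu$. For ample $H$, comparison with $A$ gives $\|g^{m*}H\|=O(\lambda^m)$.

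Let $V$ be a component of $Z^\nu$, and let $u$ be the linear part of the action of $g$ on $\Alb(V)$. Choose curves $C_1,\dots,C_s\subset V$ such that the sum map $\sigma:\prod C_j\to\Alb(V)$ is surjective. Write $p_j:\prod C_j\to\Alb(V)$ for its summands. For a nef class $D$ on $\Alb(V)$, the class
$$s\sum_jp_j^*D-\sigma^*D=\sum_{j<l}(p_j-p_l)^*D$$
is nef. Therefore $\sum_jD\cdot C_j>0$ for nonzero nef $D$, and this sum is comparable to a norm on the nef cone.

For an ample class $\Theta$ on $\Alb(V)$, we have $u^{m*}\Theta\cdot C_j\leq c\,g^{m*}H\cdot C_j$. Hence $\|u^{m*}\Theta\|=O(\lambda^m)$. By positivity of the Rosati form, the eigenvalues of $u$ have modulus at most $\lambda^{1/2}$. Let $R\in\ZZ[t]$ be the product of the characteristic polynomials of these $u$, over all $V$. Then $R(\lambda)\neq0$.

Let $M$ be a line bundle on $X$ with $M|_Z\equiv0$. Since $\Pic^0(V)_{\mathrm{red}}$ is dual to $\Alb(V)$, a multiple $M'$ of $R(g^*)M$ has a trivialization $\tau$ on $Z^\nu$. The ratio of the two pullbacks of $\tau$ is locally constant on $(Z^\nu\times_ZZ^\nu)_{\mathrm{red}}$, so $g$ fixes it. The corresponding ratio for $g^*\tau\otimes\tau^{-1}$ is therefore $1$. A $p$-power of this section descends to $Z$, by descent for perfect schemes \cite[Theorem 4.1]{BS}. Thus $(g^*-1)R(g^*)M$ is torsion on $Z$.

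By Lemma \ref{per}(2), $L_i$ lies in the kernel of $N^1(X)\to N^1(Z)$. This is a rational subspace, so $L_i$ is a real combination of such $M$. We conclude that $(\lambda-1)R(\lambda)L_i\in N_0$.
\end{proof}

\begin{prop}\label{contract}
There is a $G$-equivariant birational morphism $f:X\to Y$ onto a normal projective variety with an ample eigenframe. It contracts exactly the curves in $Z$.
\end{prop}
\begin{proof}
Let $A'\in N_0$ be a rational class close to $A$, represented by a $\QQ$-line bundle which is torsion on $Z$. Then $\mathbb B_+(A')\subset\mathbb B_+(A)=Z$. So $A'$ is positive on curves not contained in $Z$, and vanishes on the others. Thus it is nef with null locus $Z$.

By Keel's theorem \cite[Theorem 0.2]{Keel}, a nef line bundle in characteristic $p$ is semiample if its restriction to its null locus is. Hence all these $A'$ define one birational contraction $f:X\to Y$, and they are pullbacks of ample classes. Since $Z$ is invariant, the action descends to $Y$. The classes $A'$ span $N_0$, and $A$ is a convex combination of them. So the $L_i$ descend to an ample eigenframe.
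\end{proof}

The singular locus of $Y$ is invariant, hence finite. Thus $U=Y_{\mathrm{reg}}$ has finite boundary.

\section{The cotangent bundle}\label{cot}

In this section $Y$ has an ample eigenframe and $U=Y_{\mathrm{reg}}$. The span of the $L_i$ need not be rational, and $Y$ need not be $\QQ$-factorial. We must therefore pass from $A$ to rational polarizations, and work with Weil divisors.

\subsection{A Hodge index theorem for Weil divisors}
Since $n\geq3$, we have $\CH_{n-2}(U)=\CH_{n-2}(Y)$. So the product of two Weil divisors, and the second Chern class of a bundle on $U$, can be intersected with $n-2$ classes of $N^1(Y)$. For ample $H_1,\dots,H_{n-2}$, the form
$$q_{H_1,\dots,H_{n-2}}(D,D')=D\cdot D'\cdot H_1\cdots H_{n-2}$$
on $\Cl(Y)_\RR$ satisfies the hypothesis of Lemma \ref{lor}. For rational $H_j$ it is computed on a smooth projective surface in $U$, and the general case is a limit.

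The next proof passes from an inequality on every hypersurface to a global vanishing. This is the local Hodge index argument used in \cite[Section 6]{HX}. For Cartier divisors the lemma is due to Nakayama \cite[Lemma 3.2]{Zh}.

\begin{lem}\label{hl}
Let $D\in\Cl(Y)_\RR$ and let $A_0$ be ample. If $D\cdot A_0^{n-1}=D^2\cdot A_0^{n-2}=0$, then $D$ lies in the kernel of every form $q_{H_1,\dots,H_{n-2}}$.
\end{lem}
\begin{proof}
By Lemma \ref{lor}(1), $D\in\ker q_{A_0,\dots,A_0}$. We replace the factors one at a time. Suppose that $D\in\ker q_{A_0,H_2,\dots,H_{n-2}}$ with the $H_j$ ample. For every ample $H$, the class $D$ is then orthogonal to $A_0$ for $q_{H,H_2,\dots,H_{n-2}}$. Hence
$$D^2\cdot H\cdot H_2\cdots H_{n-2}\leq0.$$
This linear function of $H$ vanishes at the interior point $A_0$ of the ample cone, so it is zero. Lemma \ref{lor}(1) now gives $D\in\ker q_{H,H_2,\dots,H_{n-2}}$.
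\end{proof}

Let $N(U)$ be the quotient of $\Cl(Y)_\RR$ by the common kernel of these forms. By Lemma \ref{hl}, $q_{A,\dots,A}$ is nondegenerate on $N(U)$. The lemma also shows that a divisor which is numerically trivial on a surface section is zero in $N(U)$. So $N(U)$ has finite dimension, and we fix a norm on it.

\subsection{Strong semistability}
\begin{lem}\label{slope}
There is $c>0$ with the following property. For every $e\geq0$ and every subsheaf $\mathcal F\subset F^{e*}\Omega^1_U$ of rank $r>0$, the class $\eta=c_1(\mathcal F)/(rp^e)$ satisfies
$$\|\eta\|\leq-c\,\eta\cdot A^{n-1}.$$
\end{lem}
\begin{proof}
Choose a very ample $H$ such that $\Omega^1_U$ embeds in a direct sum of copies of $\cO(H)$. The same holds for $g^*H$, for every $g\in G$. Taking determinants shows that $g^*H-\eta$ is $\QQ$-linearly equivalent to an effective divisor.

Let $M$ be a globally generated line bundle on $U$. Then $(g^*H-\eta)\cdot M$ is an effective cycle class. We have $L_i^2\cdot A^{n-2}=0$ by the argument for Lemma \ref{per}(1). Since $A$ is ample, it follows that $L_i^2\cdot M\cdot A^{n-3}=0$. Therefore
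$$\eta\cdot M\cdot L_i\cdot A^{n-3}\leq g^*H\cdot M\cdot L_i\cdot A^{n-3}\leq c'\sum_{j\neq i}\chi_j(g)\,L_j\cdot M\cdot L_i\cdot A^{n-3},$$
where $c'A-H$ is ample. We can make all $\chi_j(g)$ with $j\neq i$ arbitrarily small. So the left side is at most zero, and summing over $i$ gives
$$\eta\cdot M\cdot A^{n-2}\leq0.$$

For a Weil divisor $D$, the bundles $\cO(mH\pm D)$ are globally generated on $U$ for large $m$. Also $c'A-H$ is a positive combination of very ample classes. Hence
$$|\eta\cdot D\cdot A^{n-2}|\leq-m\,\eta\cdot H\cdot A^{n-2}\leq-mc'\,\eta\cdot A^{n-1}.$$
Let $D$ run through a basis of $N(U)$, and use that $q_{A,\dots,A}$ is nondegenerate.
\end{proof}

\subsection{Essential finiteness}
We use two theorems of Langer. Bogomolov's inequality holds for sheaves on a smooth projective variety which are strongly semistable with respect to nef divisors with nonzero product \cite[Theorem 3.2]{La04}. On a polarized projective variety, slope semistable reflexive sheaves form a bounded family once the three leading coefficients of the Hilbert polynomial are fixed \cite[Theorem 4.4]{La04}.

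\begin{prop}\label{essfin}
If $k=\Fbar$, then $\Omega^1_U$ is essentially finite.
\end{prop}
\begin{proof}
The Chern classes $c_1,c_2$ of $\Omega_U^1$ are invariant. By Lemma \ref{per}(1),
$$c_1\cdot A^{n-1}=c_2\cdot A^{n-2}=0.$$
Lemma \ref{slope} gives $c_1=0$ in $N(U)$. It also gives a neighborhood $\mathcal N$ of $A$ in the ample cone such that $\eta\cdot H_1\cdots H_{n-1}\leq0$ for all $\eta$ as there and all $H_j\in\mathcal N$. So $\Omega^1_U$ is strongly semistable with respect to all these polarizations.

For rational $H_j\in\mathcal N$, Bogomolov's inequality gives
\begin{equation}\label{bog}
c_2\cdot H_1\cdots H_{n-2}\geq0.
\end{equation}
To see this on the singular variety $Y$, pull back to a smooth projective alteration and extend reflexively. Strong semistability is preserved by generically finite pullback. The intersection number is multiplied by the degree, because the $H_j$ can be moved off $Y\setminus U$.

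By continuity, \eqref{bog} holds on $\mathcal N^{n-2}$. A multilinear function which is nonnegative near a point and vanishes there is zero. So $c_2\cdot H^{n-2}=0$ for all $H$.

Fix a very ample $H$ proportional to a class in $\mathcal N$, with a surface section $S$. Let $E_e$ be the reflexive extension of $F^{e*}\Omega^1_U$ to $Y$. The class $K_S$ is the restriction of a Weil divisor, so Riemann--Roch gives $\chi(E_e|_S(m))=n\chi(\cO_S(m))$. Thus the three leading coefficients of the Hilbert polynomial of $E_e$ do not depend on $e$, and the $E_e$ form a bounded family.

All $E_e$ are defined over one finite field. They are therefore represented by rational points of finitely many Quot schemes over this field, and fall into finitely many isomorphism classes. Hence $F^{a*}\Omega^1_U\cong F^{b*}\Omega^1_U$ for some $a<b$. By Lange--Stuhler \cite{LS}, a finite \'etale cover trivializes $F^{a*}\Omega^1_U$.
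\end{proof}

\section{The identity component of the fundamental group scheme}\label{nori}

In this section $k=\Fbar$, and $U,x,h$ are as in Theorem \ref{key}. Choose a model $U_0$ over $\FF_q$ on which $x$ and $h$ are defined. Let $\Phi:U\to U$ be the $k$-linear $q$-Frobenius. It induces an endomorphism $\varphi$ of $\pi=P\rtimes\Gamma$ which commutes with $h$. The model gives $\pi$ an $\FF_q$-structure, and $\varphi$ is its $q$-Frobenius. Put $P_e=\varphi^e(P)$.

\subsection{Frobenius as a contraction}
For a vector bundle $E$, the powers of the ideal of the diagonal filter $F^{e*}F^e_*E$ with graded pieces
\begin{equation}\label{filt}
E\otimes\operatorname{coker}\bigl(F^{e*}\Omega^1_U\otimes\Sym^{j-p^e}\Omega_U^1\to\Sym^j\Omega_U^1\bigr).
\end{equation}
The second factors lie in $\cC(U)$.

\begin{lem}\label{frob}
The triple $(P,\varphi,h)$ has the following properties.
\begin{enumerate}
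\item The endomorphism $\varphi$ is injective, every $P_e$ is open, and every open subgroup of $P$ contains some $P_e$.
\item For each $m\geq1$, the finite quotients of $P$ on which $h^m$ acts trivially have bounded order.
\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{filt} and Lemma \ref{ext}, $F^e_*$ preserves $\cC(U)$. So does $\Phi^e_*$, since $\Phi$ differs from a power of $F$ by a semilinear automorphism. Moreover $\varphi$ is bijective on $\Gamma$. By Lemma \ref{ind}, $\varphi$ is injective and
\begin{equation}\label{coset}
P/P_e=\pi/\varphi^e(\pi)\cong(\Phi^e)^{-1}(x)\subset U,
\end{equation}
compatibly with $h$. For $E\in\cC(U)$ and large $e$, an \'etale cover trivializes $\Phi^{e*}E$. This means that $P_e$ acts trivially on $E_x$, which completes (1).

For (2) we may assume $m=1$. Let $\mu$ be the length at $x$ of the fixed scheme of $h$. Let $C_0$ be the kernel of a finite quotient on which $h$ acts trivially, and choose $P_e\subset C_0$. Let $Q$ be the quotient of $P$ by the normal core of $P_e$, and let $R\subset C\subset Q$ be the images of $P_e\subset C_0$. Consider the finite scheme
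$$T=\{(c,y)\in C\times Q/R:\ c\,h(y)=y\}.$$
By \eqref{coset}, its fiber over $1\in C$ has length at most $\mu$. Since $C$ is local, Nakayama's lemma gives $|T|\leq\mu|C|$, where $|\cdot|$ denotes length.

The inverse image of $T$ in $C\times Q$ has length $|R||T|$. It is isomorphic to $R\times Q$ through
$$(r,y)\longmapsto(y\,r\,h(y)^{-1},y).$$
Here the first entry lies in $C$ because $h$ acts trivially on $Q/C$. Thus $|T|=|Q|$, and $[P:C_0]=|Q|/|C|\leq\mu$.
\end{proof}

\subsection{Nilpotency}
The first step below adapts to group schemes the use of normal cores in the work of Gl\"ockner and Willis on contraction groups \cite{GW}.

\begin{prop}\label{nilp}
Let $P$ be any connected profinite group scheme over $\Fbar$, with an endomorphism $\varphi$ and a commuting automorphism $h$ satisfying (1) and (2) of Lemma \ref{frob}. Then $P$ is nilpotent.
\end{prop}
\begin{proof}
We use induction on $[P:P_1]$. If this index is $1$, then $P=\bigcap P_e$ is trivial. Otherwise $P$ is infinite.

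\emph{Step 1: a normal subgroup not contained in $P_1$.} Let $N_e$ be the normal core of $P_e$ in $P$. Put
$$K_e=\varphi^{-e}(N_e),\qquad K=\bigcap_eK_e.$$
The group $N_{e+1}$ lies in the normal core $\varphi(N_e)$ of $P_{e+1}$ in $P_1$. So the open subgroups $K_e$ decrease. The group $K$ is $h$-stable. Each group
$$\varphi^j(K)=\bigcap_{e\geq j}\varphi^{-(e-j)}(N_e)$$
is normal in $P$. In particular $\varphi^{e+1}(K)\subset N_e$ for all $e$, so $\varphi(K)\subset K$.

Suppose that $K\subset P_1$. The ideal of $P_1$ is finitely generated, so $K_e\subset P_1$ for some $e$. Then $N_e\subset P_{e+1}$, and hence $N_e\subset N_{e+1}\subset\varphi(N_e)$. It follows that $N_e\subset\bigcap_jP_j=1$. This is impossible, since $N_e$ is open and $P$ is infinite. Thus $K\not\subset P_1$.

\emph{Step 2: $\varphi(K)$ is open in $K$.} Put $J_j=K\cap P_j$. The map $\varphi$ induces closed immersions
$$J_j/J_{j+1}\longrightarrow J_{j+1}/J_{j+2}$$
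of schemes of length at most $[P:P_1]$. These lengths are therefore constant for $j\geq j_0$, for some $j_0$. Comparing indices shows that $\varphi(J_{j_0})$ surjects onto $J_{j_0+1}/J_m$ for every $m>j_0$. Being closed, it equals $J_{j_0+1}$. So $\varphi(K)$ contains an open subgroup of $K$.

\emph{Step 3: $K$ is central.} Fix $m\geq1$, and put $M_j=\varphi^j(K)/\varphi^{j+m}(K)$. By Step 2, $M_0$ is finite. Since the ground field is $\Fbar$, some power $h^a$ acts trivially on $M_0$. It then acts trivially on every $M_j$.

Let $C_j$ be the kernel of the conjugation action of $P$ on $M_j$. It is open, and $h^a$ acts trivially on $P/C_j$. By (2), finite intersections of the $C_j$ have bounded index. So $\bigcap_jC_j$ is open, and contains some $P_c$. In particular $P_c$ acts trivially on $M_c$. Transporting by $\varphi^c$, we see that $P$ acts trivially on $K/\varphi^m(K)$. As $\bigcap_m\varphi^m(K)=1$, the group $K$ is central.

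\emph{Step 4: induction.} Let $Z(P)$ be the center, and put
$$Z=\bigcap_{j\geq0}\varphi^{-j}(Z(P)).$$
This is an $h$-stable central subgroup containing $K$. Injectivity of $\varphi$ gives $\varphi^{-1}(Z(P))\subset Z(P)$, so $\varphi^{-1}(Z)=Z$. Thus $P/Z$ again satisfies (1) and (2). The new index $[P:ZP_1]$ is smaller than $[P:P_1]$ by Step 1. Hence $P/Z$ is nilpotent, and so is $P$.
\end{proof}

\subsection{The abelianization}
\begin{proof}[Proof of Theorem \ref{key}]
By Proposition \ref{nilp}, $P$ is nilpotent, say of class $c$. Suppose that $p^a$ kills $P^{\ab}$. Choose a smooth projective curve $C\subset U$ and a line bundle $L$ on $U$ of degree $d>0$ on $C$. Put $V=F^e_*L$. By \eqref{filt} and Lemma \ref{ext}, $F^{e*}V\otimes L^{-1}$ lies in $\cC(U)$. Hence $V|_C$ has slope $d/p^e$, and $\mathcal End(V)$ lies in $\cC(U)$.

The action of $\pi$ on the algebra $\operatorname{End}(V_x)$ is a homomorphism $\pi\to\PGL(V_x)$. Let $Q\subset\Pi$ be the finite images of $P\subset\pi$. Let $\widehat Q\subset\widehat\Pi$ be their inverse images in $\GL(V_x)$. We say that a character of one of these groups has \emph{weight} $N$ if it is $t\mapsto t^N$ on scalars.

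Let $\gamma_i$ be the lower central series of $\widehat Q$, so that $\gamma_{c+2}=1$. For $i\geq2$, the commutative group $\gamma_i/\gamma_{i+1}$ is generated by the image of the commutator pairing
$$Q^{\ab}\times\gamma_{i-1}\longrightarrow\gamma_i/\gamma_{i+1}.$$
So it is killed by $p^a$. Therefore $\gamma_2\cap\Gm\subset\mu_{p^{ac}}$.

The commutative group $\widehat Q/\gamma_2\mu_{p^{ac}}$ is thus an extension of $Q^{\ab}$ by $\Gm/\mu_{p^{ac}}\cong\Gm$. Its $p^a$-th power map defines a character $\theta_0$ of $\widehat Q$ of weight $p^{a(c+1)}$. By construction, $\theta_0$ is invariant under conjugation by $\widehat\Pi$.

The quotient $\widehat\Pi/\ker\theta_0$ is a central extension of the finite constant group $\Pi/Q$ by $\Gm$. Its class in $H^2(\Pi/Q,k^\times)$ has finite order $b$ prime to $p$, since $k^\times$ is uniquely $p$-divisible. Hence $\widehat\Pi$ has a character $\theta$ of weight $N=bp^{a(c+1)}$.

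Now $V_x^{\otimes N}\otimes\theta^{-1}$ is a representation of $\pi$. The associated bundle $E\in\cC(U)$ satisfies $\mathcal End(E)\cong\mathcal End(V^{\otimes N})$ as algebras. So $V^{\otimes N}\cong E\otimes M$ for a line bundle $M$. Comparing slopes on $C$ gives
$$\frac{b\,p^{a(c+1)}d}{p^e}=\deg M|_C\in\ZZ.$$
As $b$ is prime to $p$, this fails for large $e$.
\end{proof}

\section{An irregular \'etale cover}\label{irreg}

In this section a finitely generated abelian group $G$ acts on a normal projective variety $Y$ with an ample eigenframe. Let $U=Y_{\mathrm{reg}}$, and let $S\subset U$ be a surface section. We prove the following result.

\begin{prop}\label{cover}
Some connected finite \'etale cover $S'$ of $S$ has $b_1(S')>0$.
\end{prop}

Until Section \ref{spec} we assume $k=\Fbar$. Fix $x\in S(k)$, and models $S_0\subset U_0$ over $\FF_q$ on which $x$ and the action of $G$ are defined. We keep the notation $P,\Gamma,\varphi$. By \eqref{lef},
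$$\pi_1(S_0)=\pi_1(U_0)=\Gamma\rtimes\widehat\ZZ,$$
where a generator of $\widehat\ZZ$ acts by $\varphi$.

\subsection{Finite monodromy}
The way in which companions are combined with Kronecker's theorem below is known from the study of unit-root $F$-isocrystals; see \cite{Ko}. The group $G$ supplies the control at the places above $p$.

\begin{lem}\label{mono}
Let $V$ be a continuous finite-dimensional $\QQ_p$-representation of $\Gamma$ which is isomorphic to its twist by $\varphi$. Then an open subgroup of $\Gamma$ acts unipotently on $V$.
\end{lem}
\begin{proof}
It suffices to show that each irreducible constituent $\rho$ of $V\otimes\Qbar_p$ has finite image. After enlarging $\FF_q$, there is a matrix $T$ of determinant $1$ with $T\rho(\gamma)T^{-1}=\rho(\varphi\gamma)$. Both $T$ and $\rho$ are defined over a finite extension $E$ of $\QQ_p$. The matrix $T$ normalizes the order spanned by $\rho(\Gamma)$ in the full matrix algebra, so it lies in a compact subgroup. Thus $\rho$ extends continuously to $\pi_1(S_0)$. Its determinant has finite order, because the geometric part of $\pi_1(S_0)^{\ab}$ is finite \cite{KL}.

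By \cite{Cr}, $\rho$ corresponds to an irreducible unit-root convergent $F$-isocrystal on $S_0$. It is overconvergent, as $S_0$ is projective. Let $\mathcal L$ be an $\ell$-adic companion, with $\ell\neq p$. By \eqref{lef}, $\ell$-adic coefficients on $S_0$ and on $U_0$ are the same. We regard $\mathcal L$ as a coefficient on $U_0$. By Theorem \ref{comp}(2), a subgroup $G'\subset G$ of finite index fixes its isomorphism class.

Fix any embedding $\Qbar\to\Qbar_p$, and let $\mathcal E$ be the corresponding companion of $\mathcal L$ on $U_0$. Its Newton polygons at closed points are determined by $\mathcal L$. So the locus where they jump is $G'$-invariant. It is finite by Lemma \ref{per}, and hence empty by Theorem \ref{comp}(3).

Thus $\mathcal E|_{S_0}$ has a slope filtration. It is irreducible, being a companion of $\mathcal L|_{S_0}$, and $S_0$ is projective. So it has only one slope. This slope is zero, since the determinant has finite order.

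The Frobenius eigenvalues of $\rho$ at closed points of $S_0$ therefore have absolute value $1$ at all places. By Kronecker's theorem they are roots of unity. They have bounded degree over $E$, so they lie in a finite set. By Chebotarev's theorem, the trace of $\rho$ takes finitely many values. As $\rho$ is absolutely irreducible, its image is finite by Burnside's theorem.
\end{proof}

\subsection{Proof of Proposition \ref{cover} over $\Fbar$}
The group $G$ permutes the finite set $U_0(\FF_q)$. So some $h\in G$ with $\chi_1(h)\neq1$ fixes $x$. The fixed locus of $h^m$ is a proper closed subset. It is $G$-invariant because $G$ is abelian, so it is finite. By Proposition \ref{essfin}, Theorem \ref{key} applies.

\emph{Step 1: a $p$-divisible quotient.} Let $D$ be the covariant Dieudonn\'e module of $P^{\ab}$, that is, the inverse limit of those of its finite quotients. It is a linearly compact module over $W=W(k)$, with operators $\mathsf F,\mathsf V$ such that $\mathsf{FV}=\mathsf{VF}=p$. The operator $\mathsf V$ corresponds to Frobenius and is topologically nilpotent. By Lemma \ref{frob}(1), $D/\mathsf VD$ has finite length. So $D$ is finitely generated over the noetherian skew power series ring $W[[\mathsf V]]$.

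Hence the $p$-power torsion of $D$ is killed by a single power of $p$. Let $D'$ be the quotient of $D$ by this closed submodule. By Theorem \ref{key}, $D'\neq0$.

The operator $\mathsf V$ is injective on $D'$, and $p$ kills $D'/\mathsf VD'$. By the snake lemma, the kernel and the cokernel of $\mathsf V$ on $D'/pD'$ have the same length. Now $D'/pD'$ is finitely generated over the skew discrete valuation ring $k[[\mathsf V]]$, and its rank is the difference of these lengths. So it has finite length, and $D'$ is a free $W$-module of finite rank.

\emph{Step 2: removing the monodromy.} The group $\Gamma$ acts on $D'$ by conjugation. The action is continuous, since each $D'/p^rD'$ corresponds to a finite quotient of $P$. The map $\varphi$ acts bijectively on $D'[1/p]$, because $\varphi(P)$ is open. Both actions commute with $\mathsf F$.

Choose a nonzero isoclinic summand $I$ of $D'[1/p]$, of slope $s/t$. By the Dieudonn\'e--Manin theorem,
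$$V=\{v\in I:\ \mathsf F^tv=p^sv\}$$
is a finite-dimensional $\QQ_p$-space which spans $I$. It satisfies the hypothesis of Lemma \ref{mono}. So an open subgroup $\Gamma'$ acts unipotently on $I$, and the isocrystal of $\Gamma'$-coinvariants of $I$ is nonzero.

Let $D''$ be the image of $D'$ in these coinvariants. The modules $D''/p^rD''$ give $\Gamma'$-invariant surjections from $P$ onto finite connected commutative group schemes $Q_r$ of unbounded order. Let $U'$ be the cover attached to $\Gamma'$. The surjections extend to
$$\pi(U')=P\rtimes\Gamma'\longrightarrow Q_r,$$
and so define $Q_r$-torsors on $U'$.

\emph{Step 3: restriction to the surface.} Let $S'\subset U'$ be the inverse image of $S$, which is connected by \eqref{lef}. The restricted torsors correspond to homomorphisms $Q_r^\vee\to\Pic_{S'}$ from the Cartier duals \cite[III, \S4]{Mi}. We claim that these are injective.

Otherwise $Q_r$ has a simple quotient, equal to $\alpha_p$ or $\mu_p$, whose torsor is trivial on $S'$. This torsor is nontrivial on $U'$, because $\pi(U')$ surjects onto its group. On a smooth variety, the groups of $\alpha_p$-torsors and of $\mu_p$-torsors embed functorially in the space of global $1$-forms \cite[III, 4.14]{Mi}. We obtain a nonzero form $\omega$ on $U'$ whose pullback to $S'$ vanishes.

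Since $\omega$ is a morphism $\cO\to\Omega^1_{U'}$ in $\cC(U')$, it vanishes nowhere. It therefore gives a nonzero section of the conormal bundle of $S'$. That bundle is a sum of anti-ample line bundles, a contradiction.

So the projective group scheme $\Pic^\tau_{S'}$ has finite subgroups of unbounded order. It has positive dimension, and $b_1(S')>0$. \qed

\subsection{Proof of Proposition \ref{cover} over any $k$}\label{spec}
Choose a basis of $N^1(Y)$ consisting of ample line bundles, in which $A$ has positive coordinates. Spread out $Y$, these bundles, the action of $G$ and the equations of $S$ over a finitely generated $\FF_p$-subalgebra of $k$. After shrinking the base, we may assume the following:
\begin{itemize}
\item the family is flat and projective, with normal integral geometric fibers;
\item the chosen line bundles are relatively ample;
\item $S$ spreads to a smooth family of surface sections in the smooth locus.
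\end{itemize}

Let $Y_b$ be the fiber over an $\Fbar$-point. A line bundle $M$ is numerically trivial if and only if $M\cdot H^{n-1}=M^2\cdot H^{n-2}=0$ for an ample $H$. These numbers are constant in the family. So specialization gives a $G$-equivariant linear map $N^1(Y)\to N^1(Y_b)$, and the image of $A$ is ample. Each $L_i$ is a limit of classes $\chi_i(g)^{-1}g^*A$, so its image is nef. Thus $Y_b$ has an ample eigenframe.

By the previous case, $S_b$ has a connected finite \'etale cover with $b_1>0$. Since the family of surfaces is smooth and proper, this cover extends over the strict henselization of the base at $b$. By smooth proper base change, its geometric generic fiber is connected and has the same $b_1$. This gives the required cover of $S$. \qed

\section{The classification}\label{class}

\subsection{Proof of Theorem \ref{main}}
Let $f:X\to Y$ be given by Propositions \ref{frame} and \ref{contract}. It has property (3). Put $U=Y_{\mathrm{reg}}$.

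By \eqref{lef}, $\pi_1(U)$ is topologically finitely generated. The first Betti number does not decrease in finite \'etale covers. So we may take the cover in Proposition \ref{cover} to come from a characteristic open subgroup. Let $U'\to U$ be the corresponding Galois cover, with group $\Delta$, and let $Y'$ be the normalization of $Y$ in $k(U')$. Then $Y=Y'/\Delta$, and $\Delta$ acts freely on $U'$.

Every element of $G$ lifts to $Y'$. The lifts form an extension $\widetilde G$ of $G$ by $\Delta$, which acts on $Y'$ with an ample eigenframe. It remains to show that $Y'$ is an abelian variety.

\emph{Step 1: the Albanese map.} Let $\ell\neq p$. By \eqref{lef} and Proposition \ref{cover}, the groups
$$H^1(U',\mu_{\ell^r})=\Cl(Y')[\ell^r]$$
have unbounded order. The group $\Cl(Y')$ is an extension of a finitely generated group by the points of the dual of the birational Albanese variety $B_0$ of $Y'$; see \cite{Lang}. Hence $B_0\neq0$.

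By \cite[Theorem 1.3]{Hu}, applied to a suitable abelian subgroup of finite index in $\widetilde G$, the dimension of $B_0$ is $0$ or $n$. So it is $n$. The Albanese map $a:Y'\dashrightarrow B_0$ is equivariant and nonconstant. The closure of a general fiber has invariant intersection numbers, so it has dimension zero by Lemma \ref{per}(1). Thus $a$ is dominant and generically finite.

Pull the $L_i$ back to the graph of $a$, and push them forward to $B_0$. We get pseudo-effective eigenclasses with the characters $\chi_i$, whose sum is big. On an abelian variety, pseudo-effective classes are nef and big classes are ample. So $B_0$ has an ample eigenframe, and so does every normal equivariant finite cover of it.

\emph{Step 2: the separable part.} Let $B_s$ be the normalization of $B_0$ in the separable closure of $k(B_0)$ in $k(Y')$. The branch locus of $B_s\to B_0$ is invariant, hence finite, hence empty by purity. By the Serre--Lang theorem, $B_s$ is an abelian variety.

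\emph{Step 3: the inseparable part.} For large $e$ we have $k(Y')\subset k(B_s)^{1/p^e}$. The latter is the function field of an abelian variety $B_1$. The action of $\widetilde G$ extends uniquely to this field. It is regular on $B_1$, since birational maps of abelian varieties are isomorphisms.

Suppose that $k(B_1)\neq k(Y')$. The derivations of $k(B_1)$ over $k(Y')$ define a nonzero invariant saturated subsheaf $\mathcal F$ of the trivial bundle $T_{B_1}$. By Lemma \ref{per}(1), $\det(T_{B_1}/\mathcal F)$ has degree zero with respect to an ample class. The Pl\"ucker coordinates of $\mathcal F$ are sections of this line bundle. The nonzero ones therefore vanish nowhere, and their ratios are constant.

Hence $\mathcal F=\mathfrak h\otimes\cO$ for a restricted Lie subalgebra $\mathfrak h\subset\operatorname{Lie}(B_1)$. The quotient of $B_1$ by the corresponding subgroup of height one is an abelian variety. Its function field is $k(Y')\,k(B_1)^p$. This field is $\widetilde G$-stable and has smaller degree over $k(Y')$. Repeating the construction, we reach an abelian variety $B$ with $k(B)=k(Y')$, finite over $B_0$.

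\emph{Step 4: conclusion.} Both $Y'$ and $B$ have ample eigenframes. The loci where $Y'\dashrightarrow B$ and its inverse fail to be local isomorphisms are invariant, so they are finite. The graph is therefore finite over both varieties. By Zariski's main theorem, $Y'\cong B$. \qed

\subsection{Proof of Corollary \ref{cor}}
Choose an abelian subgroup $G'\subset\widetilde G$ of finite index which centralizes $\Delta$. Let $\gamma\in G'\cup\Delta$ have linear part $u\neq1$. The group $G'$ maps the abelian subvariety $(u-1)B$ to translates of itself. By Lemma \ref{per}(1), $(u-1)B=B$. So the fixed locus of $\gamma$ is finite and nonempty.

Apply this to an element of $G'$ of positive entropy. One of its fixed points is fixed by a subgroup of finite index, and we take it as origin. Then all torsion points have finite orbit, which proves the first claim.

Let $X$ be smooth. If it has no periodic proper subvariety of positive dimension, then $f$ is an isomorphism. If it has no rational curve, then $B\dashrightarrow X$ is a morphism by Abhyankar's lemma. So $f$ is finite, and again an isomorphism. In both cases $B\to X$ is \'etale by purity, so $\Delta$ acts freely. By the first paragraph, $\Delta$ consists of translations. \qed

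\section{Examples and further discussions}\label{exs}

\begin{ex}
Let $K$ be a totally real number field of degree $n$, and let $E$ be any elliptic curve over $k$. The totally positive units of $K$ act on $B=\cO_K\otimes_\ZZ E\cong E^n$ as a group of maximal rank \cite{DS,Hu}. The action descends to $B/\{\pm1\}$, and lifts to normalized blow-ups of finite orbits. The curve $E$ may be supersingular, and the quotient is wild when $p=2$. So $B$ in Theorem \ref{main} need not be ordinary, and $p$ may divide $|\Delta|$.
\end{ex}

\begin{ex}
Theorem \ref{main} fails for $n=2$. There are supersingular K3 surfaces with an automorphism $g$ such that $\lambda(g)$ has degree $22$ over $\QQ$ \cite{EOY}. For an automorphism coming from an abelian surface, this degree is at most $6$.
\end{ex}

\begin{rmk}
The condition $n\geq3$ enters in three places. It makes $c_2$ a cycle of positive dimension, so that Section \ref{cot} applies. It gives the finiteness of $H^1(U,\cO)$ in Lemma \ref{ext}. It also gives the isomorphism \eqref{lef}, through which we avoid any study of the singularities of $Y$.
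\end{rmk}

\end{document}
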